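\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\sA}{\mathsf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\AlgArea}{\operatorname{Area}_{\mathrm{alg}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Infinitely many harmonic maps and $H$-disks]{Beyond Br\'ezis' Open Problem 3.1: infinitely many harmonic maps and constant mean curvature disks with the same boundary}
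\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number of solutions $u\colon B_1\to\Sph$ of the Dirichlet problem
\[
-\Delta u=|\nabla u|^2u,\qquad u|_{\partial B_1}=g,
\]
on the unit disk. If $g$ runs once around a latitude circle at constant speed, there are exactly two, by the recent solution of Br\'ezis' Open Problem 3.1. We prove that for a generic parametrization of any smooth Jordan curve, the latitude circle included, \emph{every relative homotopy class contains infinitely many solutions}. For the Plateau problem we prove that, for each $H>0$, there is an open set of smooth Jordan curves in $\R^3$, each of which spans \emph{infinitely many immersed disks of constant mean curvature $H$}. This set accumulates smoothly at every circle of radius at most $1/H$. It is $C^1$-dense among the curves that span at least one such disk.

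Both results come from a surgery along a geodesic joining two zeros of the Hopf differential. A B\"acklund transformation with a large, exactly quantized spectral parameter inserts an arbitrarily large energy along this arc and has little effect elsewhere. A fixed point argument then restores the boundary values.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $B_1$ for the open unit disk of $\R^2=\C$. This paper concerns the solutions $u\colon B_1\to\Sph$ of
\begin{equation}\label{eq:HM}
-\Delta u=|\nabla u|^2u\quad\text{in }B_1,\qquad u|_{\partial B_1}=g,
\end{equation}
where $g$ is smooth. The extensions of $g$ fall into relative homotopy classes, which are told apart by the relative degree $\deg(u',u)\in\mathbb Z$. Br\'ezis--Coron \cite{BrCo} and Jost \cite{Jost} found two solutions for every nonconstant $g$ by minimizing the energy in two of these classes. After work of Soyeur and Qing \cite{Soyeur,Qing1,Qing2}, Kuwert \cite{Kuwert} determined which classes contain a minimizer. For generic $g$ all of them do.

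Much less is known about non-minimizing solutions. For the latitude circle
\[
g_R(e^{i\theta})=\bigl(R\cos\theta,R\sin\theta,\sqrt{1-R^2}\bigr)
\]
their existence was {\it Open Problem~3.1} of \cite{Brezis}. Guo, Huang, Huang, Lin and Wei \cite{GHHLW} settled it by showing that the Hopf differential of every solution vanishes, so that the two spherical caps are the only solutions. They asked what happens when the speed is not constant, when the circle is covered several times, or when the curve is not round. We show that for generic data of each of these kinds the energy of solutions is unbounded even within a single homotopy class.

If $g$ is an immersion and $u$ is a continuous extension, the \emph{rotation number} $m(u)$ is the winding number of $g'$ in an oriented trivialization of $u^*T\Sph$. Since $m(u')-m(u)=2\deg(u',u)$, it labels the classes by the integers of one parity. If $g$ is an embedding, these are the odd integers. Spaces of smooth maps carry the $C^\infty$ topology unless another one is named.

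\begin{theorem}\label{thm:main}
Let $g\colon\partial B_1\to\Sph$ be a smooth immersion, and let $m\neq0$ be the rotation number of one of its homotopy classes. For an open dense set of $\phi\in\operatorname{Diff}^+(\partial B_1)$, there is a sequence of smooth harmonic maps with trace $g\circ\phi$ and rotation number $m$ whose energies tend to infinity.

Moreover, for $g$ in a residual subset of $C^\infty(\partial B_1;\Sph)$, every relative homotopy class, with at most one exception, contains harmonic maps of arbitrarily large energy. For the embeddings in this subset there is no exception.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(1)] In particular, an arbitrarily small smooth change of speed in $g_R$ turns a problem with exactly two solutions into one with infinitely many in every class.
\item[(2)] Kuwert's theorem gives one solution per class. As far as we know, no boundary map was previously known to have solutions of unbounded energy in a fixed class.
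\item[(3)] For fixed $m$ the proof gives an open set of boundary maps. It therefore contains traces of rational functions, for which only finitely many classes have a minimizer \cite{Kuwert}.
\end{enumerate}
\end{remark}

Our second result concerns the Plateau problem for $H$-systems. An \emph{$H$-disk} is a smooth immersion $Y\colon\overline{B_1}\to\R^3$ of constant mean curvature $H>0$. A Jordan curve means a smooth embedding of $\partial B_1$ in $\R^3$, and $Y$ \emph{spans} it if $Y|_{\partial B_1}$ is a reparametrization of it.

For a curve in an open ball of radius $1/H$, Hildebrandt \cite{Hildebrandt} found one solution. Br\'ezis--Coron, Struwe and Steffen \cite{BrCoH,Struwe,Steffen} proved Rellich's conjecture that there is a second, possibly branched, solution. Espinar \cite{Espinar} and Maximo--Nunes \cite{MN} have just shown that a round circle spans no $H$-disks other than spherical caps. Higher multiplicity was known in other settings. Kapouleas \cite{Kapouleas} constructed infinitely many surfaces of higher genus spanning a circle. Chanillo and Malchiodi \cite{CM} constructed solutions of the Dirichlet problem with any given number of bubbles, for data depending on that number.

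\begin{theorem}\label{thm:cmc}
For every $H>0$ there is an open set $\mathcal U_H$ of Jordan curves with the following properties.
\begin{enumerate}
\item[(1)] Every curve in $\mathcal U_H$ spans a sequence of $H$-disks whose areas tend to infinity.
\item[(2)] Every round circle of radius at most $1/H$ is a $C^\infty$ limit of curves in $\mathcal U_H$.
\item[(3)] Every Jordan curve that spans an $H$-disk is a $C^1$ limit of curves in $\mathcal U_H$.
\end{enumerate}
\end{theorem}

\begin{remark}
A generic curve spans only finitely many minimal disks, by B\"ohme and Tromba \cite{BT}. Theorem~\ref{thm:cmc} shows that this fails for every nonzero mean curvature. Also, Hildebrandt's solution is immersed up to the boundary when the curve is analytic \cite{Gulliver,GL}. So (3) shows that $\mathcal U_H$ is $C^1$-dense among all Jordan curves in an open ball of radius $1/H$, which is the setting of Rellich's conjecture.
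\end{remark}

Both theorems rest on one mechanism. Let $q\,dz^2$, $q=u_z\cdot u_z$, be the Hopf differential of a harmonic map $u$. By a \emph{saddle connection} we mean an embedded arc in $B_1$ that joins two distinct simple zeros of $q$, contains no other zero, and is a geodesic of the flat metric $|q|\,|dz|^2$. At a simple zero of $q$ exactly one of $\partial u$ and $\bar\partial u$ vanishes. A harmonic map or an $H$-disk is \emph{nondegenerate} if its Jacobi operator has trivial Dirichlet kernel.

\begin{theorem}\label{thm:chain}
Let $u\in C^\infty(\overline{B_1};\Sph)$ be a nondegenerate harmonic map with disjoint saddle connections $I_1,\dots,I_N$, $N\ge1$. Let $j_i$ be the number of endpoints of $I_i$ at which $\partial u=0$, and let $V$ be a neighborhood of $\bigcup I_i$. For all large integers $n$ there is a smooth harmonic map $u_n$ with the same trace as $u$ such that
\[
E(u_n)=8\pi Nn+O(1),\qquad \deg(u_n,u)=\sum_{i=1}^N(1-j_i),
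\]
and $u_n\to u$ in $C^1(\overline{B_1}\setminus V)$.
\end{theorem}

The argument has three steps.

\smallskip\noindent
\textit{Step 1: surgery.} A B\"acklund transformation depends on a parameter $\lambda$ and a solution of a linear system. For large $\lambda$ it barely changes $u$ wherever the solution has a pure exponential behavior. We find values $\lambda$ of size $n$ for which one solution has this behavior on a whole annulus around the saddle connection. All the new energy is then trapped inside the annulus. The transformation is close to the identity only with a loss of derivatives, and we cancel this loss by first applying the inverse transformation on a collar.

\smallskip\noindent
\textit{Step 2: restoring the trace.} Since no derivatives are lost, Schauder's fixed point theorem glues the new map to the rest of $u$. This proves Theorem~\ref{thm:chain}.

\smallskip\noindent
\textit{Step 3: producing saddle connections.} For Theorem~\ref{thm:main} we perturb a meromorphic function with many critical points. For Theorem~\ref{thm:cmc} we perturb a Gauss map and apply the surgery twice. The first application creates two branch points and the second removes them.

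\smallskip
The transformation is the simple factor dressing of Uhlenbeck and Terng--Uhlenbeck \cite{Uhlenbeck,TU}, in the form given by Burstall, Dorfmeister, Leschke and Quintino \cite{BDLQ}. On a cylinder it produces the bubbletons of Sterling and Wente \cite{SW}, where $\lambda$ is quantized by a closed geodesic. Our condition is the Bohr--Sommerfeld rule for two turning points \cite{Fedoryuk}, written as a cross-ratio in the manner of \cite{GMN}. The expectation that two zeros can support arbitrarily many bubbles was suggested by the monodromy-free potentials of \cite{BLZ,FF}. What is new here is the use of these tools as a local surgery that is compatible with a fixed boundary condition.

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:backlund} describes the transformation. The surgery is constructed in Section~\ref{sec:surgery}, and Theorem~\ref{thm:chain} is proved in Section~\ref{sec:gluing}. Section~\ref{sec:proofs} deduces Theorems~\ref{thm:main} and~\ref{thm:cmc}, and Section~\ref{sec:further} lists what remains open. The appendices contain the proofs of two auxiliary lemmas.

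\section{Background and preliminaries}\label{sec:prelim}

\subsection{Notation}

We represent a map $u$ into $\Sph$ by the orthogonal projection
\[
P=\frac12\begin{pmatrix}1+u_3&u_1-iu_2\\ u_1+iu_2&1-u_3\end{pmatrix}
\]
of $\C^2$ onto a line $L$, and we put $P^\perp=1-P$. For unit vectors $e_1\in L$ and $e_2\in L^\perp$ write
\[
\beta=e_2^*\,de_1=a\,dz+\bar b\,d\bar z,\qquad \sA=P^\perp P_z=a\,e_2e_1^*.
\]
Thus $a$ represents $\partial u$ and $\bar b$ represents $\bar\partial u$. Along a path we always use parallel frames, for which $de_1=\beta e_2$ and $de_2=-\bar\beta e_1$. The Hopf scalar, the energy $E=\frac12\int|\nabla u|^2$ and the algebraic area $\AlgArea=\int u\cdot(u_x\times u_y)$ are
\begin{equation}\label{eq:ab}
q=4ab,\qquad E=4\int(|a|^2+|b|^2),\qquad \AlgArea=4\int(|a|^2-|b|^2).
\end{equation}
If $u$ is harmonic, then $a$ and $b$ are holomorphic sections of line bundles. We denote by $j(u)$ the number of zeros of $a$ in the domain under consideration, counted with multiplicity.

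\subsection{Removing the constraint}

For $U$ with values in $\R^3\setminus\{0\}$ set
\[
\cT(U)=\Delta U+|U|^{-2}\bigl(|\nabla U|^2U-2(U\cdot U_x)U_x-2(U\cdot U_y)U_y\bigr).
\]
If $U=e^\varphi u$ with $|u|=1$, then
\[
\cT(U)=e^\varphi\bigl((\Delta\varphi)u+\Delta u+|\nabla u|^2u\bigr).
\]
Hence $\cT(U)=0$ exactly when $\varphi$ is a harmonic function and $u$ is a harmonic map. The linearization of $\cT$ at a harmonic map is the direct sum of $\Delta$ and the Jacobi operator. The next lemma is proved in Appendix~\ref{app:correction}. Recall that $W^{2,4}\subset C^{1,1/2}$.

\begin{lemma}[Correction of Approximate Solutions]\label{lem:correction}
Let $\Omega\subset\C$ be a bounded Lipschitz domain, let $\cK$ be a set of harmonic maps that is compact in $C^1(\overline\Omega;\Sph)$, and let $\Lambda>0$. There are $\eps,C>0$ with the following property. If $u\in\cK$, $\|U\|_{C^1}\le\Lambda$ and
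\[
\|U-u\|_{W^{1,4}}+\|\cT(U)\|_{L^4}\le\eps,
\]
then there is $\zeta$ with $\cT(U+\zeta)=0$ and $\|\zeta\|_{W^{2,4}}\le C\|\cT(U)\|_{L^4}$. It depends continuously on $(u,U,\cT(U))\in C^1\times C^1\times L^4$.
\end{lemma}

\subsection{Saddle connections}

We use two standard facts from the flat geometry of quadratic differentials \cite{Strebel}. First, near a saddle connection there is a holomorphic coordinate in which the arc is $[-1,1]$ and the differential is
\begin{equation}\label{eq:normal}
4\kappa^2(1-z^2)\,dz^2,\qquad \kappa\in\C\setminus\{0\}.
\end{equation}
Indeed, choose $\kappa$ so that the periods $\int\sqrt q\,dz$ of the two arcs agree. The natural parameters then identify neighborhoods of the open arcs. The identification extends to the endpoints, near which both differentials have the form $\zeta\,d\zeta^2$.

Second, a saddle connection persists under holomorphic perturbations of $q$ that are uniformly small near it. The zeros and the period move slightly, and the new arc is the geodesic from the first zero whose direction and length are given by the new period.

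\section{The B\"acklund transformation and its Riccati equation}\label{sec:backlund}

\subsection{Definition and basic formulas}

Let $\Omega$ be a simply connected bounded Lipschitz domain, and let $u\in C^{1,1/2}(\overline\Omega;\Sph)$ be harmonic with $q\not\equiv0$. For $|\lambda|>1$ and $\mu=\lambda^2$ consider
\begin{equation}\label{eq:lax}
\psi_z=(1-\mu)\sA\psi,\qquad \psi_{\bar z}=(\mu^{-1}-1)\sA^*\psi.
\end{equation}
Write $\psi=\psi_1e_1+\lambda\psi_2e_2$. Along a path the system becomes
\begin{equation}\label{eq:linear}
d\psi_1=(\lambda b\,dz+\lambda^{-1}\bar a\,d\bar z)\psi_2,\qquad
d\psi_2=-(\lambda a\,dz+\lambda^{-1}\bar b\,d\bar z)\psi_1,
\end{equation}
so $t=\psi_2/\psi_1$ satisfies
\begin{equation}\label{eq:riccati}
dt=-\lambda(a+bt^2)\,dz-\lambda^{-1}(\bar b+\bar at^2)\,d\bar z.
\end{equation}
The matrix $\tau=t\,e_2e_1^*$ does not depend on the frame, and we also call it a solution of \eqref{eq:riccati}. We call $X=(P,dP,\tau)$ the \emph{jet} of $(u,\tau)$. In matrix form \eqref{eq:riccati} reads
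\begin{equation}\label{eq:matrix}
d\tau=\lambda\mathcal R_1(X)+\mathcal R_0(X)+\lambda^{-1}\mathcal R_{-1}(X)
\end{equation}
with fixed polynomial maps $\mathcal R_i$.

Given a solution $\psi\ne0$, let $\Pi$ be the orthogonal projection onto $\C\psi$, and put
\[
G=\Pi+c\,\Pi^\perp,\qquad c=-\bar\mu\,\frac{1-\mu}{1-\bar\mu}.
\]
The \emph{transform} $\tilde u$ is the map whose line is $\tilde L=GL^\perp$. It is a smooth function of $(P,\Pi)$, so it is regular also where $t=0$ or $t=\infty$.

\begin{lemma}[B\"acklund Transformation]\label{lem:backlund}
The solutions of \eqref{eq:lax} form a two-dimensional subspace of $C^{1,1/2}(\overline\Omega;\C^2)$. For each nonzero solution the following hold.
\begin{enumerate}
\item[(1)] The map $\tilde u$ is harmonic, $\tilde b$ and $a$ have the same zeros with the same multiplicities, and
\begin{equation}\label{eq:crum}
|\tilde b|^2=|a|^2+\partial_{\bar z}\partial_z\log|\psi|^2,\qquad
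\partial_z\log|\psi|^2=(\bar\mu^{-1}-\mu)\frac{a\,\overline{\lambda t}}{1+|\lambda t|^2}.
\end{equation}
\item[(2)] Where $t\ne0,\infty$, there is a solution $\tilde\tau$ of \eqref{eq:riccati} for $\tilde u$, with the same $\lambda$, such that the transform of $(\tilde u,\tilde\tau)$ is $(u,\tau)$.
\item[(3)] The jets are related pointwise by $\tilde X=\cB_\eta(X)$, where $\eta=1/\lambda$. The map $\cB_\eta(X)$ is smooth in $(\eta,X)$ for $\tau\neq0$ and $|\eta|<1$, including $\eta=0$. The map $\cB_0$ fixes $P$ and sends $(a,b,t)$ to $(-bt^2,-a/t^2,-t)$.
\end{enumerate}
\end{lemma}

Harmonicity is contained in \cite{BDLQ}, and \eqref{eq:crum} is an analogue of the Darboux--Crum formula. The whole lemma is checked in Appendix~\ref{app:backlund}. Note that $\cB_0$ fixes $(P,dP)$ when $a+bt^2=0$.

\subsection{Estimates for a large spectral parameter}

Consider \eqref{eq:riccati}, as $|\lambda|\to\infty$, along piecewise smooth paths $z(l)$ of unit speed and bounded length. Assume that $|a|$ and $|b|$ are bounded above and away from zero, and that $a,b$ are uniformly $o(1)$-close to an equicontinuous family. A continuous root $t_0$ of $a+bt_0^2=0$ is \emph{attracting} if
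\[
\Re(\lambda\,b\,t_0\,\dot z)\ge c_0|\lambda|
\]
for a fixed $c_0>0$.

\begin{lemma}[Attracting Roots]\label{lem:track}
Let $t_0$ be attracting, and let $t$ solve \eqref{eq:riccati} with $t(0)=t_0(0)+o(1)$.
\begin{enumerate}
\item[(a)] We have $t=t_0+o(1)$ on the whole path.
\item[(b)] Let $t'$ solve the equation with data $(\lambda',a',b')$. If $t'(0)=t(0)+o(1)$ and $|\lambda'/\lambda-1|+|a'-a|+|b'-b|\le\eps=o(1)$, then
\[
|t'-t|(l)\le e^{-c_0|\lambda|l}|t'-t|(0)+C\eps.
\]
\item[(c)] If $a,b$ have uniformly bounded derivatives on $[l_0,l]$, then
\[
|t-t_0|(l)\le e^{-c_0|\lambda|(l-l_0)}+C/|\lambda|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write the equation as $\dot t=\mathcal V(l,t)$. For $x,x'$ within a small fixed distance of $t_0(l)$,
\[
\Re\frac{\mathcal V(l,x)-\mathcal V(l,x')}{x-x'}=-\Re\bigl(\lambda b(x+x')\dot z\bigr)+O(|\lambda|^{-1})\le-c_0|\lambda|.
\]
Therefore a function $x$ with $|\dot x-\mathcal V(l,x)|\le\eps|\lambda|$ satisfies
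\[
|x-t|(l)\le e^{-c_0|\lambda|l}|x-t|(0)+\eps/c_0
\]
as long as $x$ and $t$ stay within that distance. For (a), take for $x$ a mollification of $t_0$ at scale $|\lambda|^{-1/2}$. Then $x-t_0$ and $\eps$ are $o(1)$, and the estimate prevents $t$ from leaving. For (b) take $x=t'$, and for (c) take $x=t_0$ on $[l_0,l]$.
\end{proof}

\section{Surgery along a saddle connection}\label{sec:surgery}

\subsection{The domain and the paths}

On $\C\setminus[-1,1]$ write $z=\cosh(\xi+i\vartheta)$ with $\xi>0$, and $\sqrt{z^2-1}=\sinh(\xi+i\vartheta)$. Put
\[
h=\Re\int_1^z\sqrt{z^2-1}\,dz=\tfrac14\sinh2\xi\cos2\vartheta-\tfrac12\xi.
\]
Fix $\ell>0$ and let $\rho=(\xi+\eps_0|\sin2\vartheta|)/\ell$. Along a level curve of $\rho$, for $0\le\vartheta\le\pi/2$,
\[
-\frac{dh}{d\vartheta}=\tfrac12\sinh2\xi\sin2\vartheta+\eps_0\cos2\vartheta\,(\cosh2\xi\cos2\vartheta-1).
\]
The second term is positive near both ends of the interval. Elsewhere the first term dominates if $\eps_0$ is small. Fix $\eps_0<\ell/2$ so that the sum is positive whenever $1\le\rho\le5$, and set
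\[
\Omega=[-1,1]\cup\{\rho<5\},\qquad \cN=\{3\le\rho\le5\},\qquad \cC=\{\rho=4\}.
\]
The domain $\Omega$ is a curvilinear diamond, which shrinks to $[-1,1]$ as $\ell\to0$. Its right, top, left and bottom corners are $z_R,z_T,z_L,z_B$. The top and bottom points of $\cC$ are $z_+$ and $z_-$. For a small $\vartheta_0>0$ let
\[
\cN^\pm=\{2\le\rho\le5,\ \pm\sin\vartheta\ge-\vartheta_0\}.
\]
We use the following paths.
\begin{enumerate}
\item[(P1)] From $z_R$ to any point in the right half of $\cN$, go along the real axis and then along a level curve of $\rho$. The left half is reached from $z_L$ in the same way.
\item[(P2)] From $z_T$ to a point of $\cN^+\setminus\cN^-$, go along the imaginary axis and then along a level curve. To reach a point of $\cN^+\cap\cN^-$, go in this way to the real point of $\{\rho=1\}$ on the same side, and then follow a straight segment in the coordinates $(\rho,\vartheta)$. The set $\cN^-$ is reached symmetrically from $z_B$.
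\item[(P3)] The vertical segment from $z_+$ to $z_-$.
\end{enumerate}
The function $h$ decreases along (P1). It increases along (P2) once $\vartheta_0$ is small. In both cases its arclength derivative is bounded away from zero.

Fix $\kappa\ne0$. A set $\cK$ of harmonic maps $\Omega\to\Sph$ is \emph{admissible} if it is bounded in $C^{1,1/2}(\overline\Omega)$, compact in $C^1(\overline\Omega)$, and its members satisfy
\begin{equation}\label{eq:admissible}
|q-4\kappa^2(1-z^2)|\le\delta_0|\kappa|^2\quad\text{on }\Omega.
\end{equation}
Here $\delta_0>0$ depends only on $\Omega$, and is so small that the assertions of the next paragraph hold.

For $u\in\cK$ the function $q$ has two zeros in $\Omega$, near $\pm1$. On $\{1\le\rho\le5\}$ let $p$ be the branch of $\sqrt{-ab}$ close to $-\kappa\sqrt{z^2-1}$, and put
\[
t_*=\frac pb,\qquad \omega=\oint_{\cC}p\,dz,\qquad \lambda_0=\frac{2\pi in}{\omega}.
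\]
Then $\omega/\kappa$ is close to $\pi i$. For $|\lambda-\lambda_0|\le\sqrt n$ and large $n$, the function $\lambda p/2n$ is therefore close to $-\sqrt{z^2-1}$. Hence \emph{$t_*$ is attracting along \textup{(P1)}, and $-t_*$ is attracting along \textup{(P2)}}. Along (P3) we have $\dot z=-i$, so the root $t_0$ with $bt_0$ close to $i\kappa\sqrt{1+|z|^2}$ is attracting. \emph{This root equals $-t_*$ at $z_+$ and $t_*$ at $z_-$.} With the same $\lambda$, these statements also hold for any map that is $o(1)$-close to $u$ in $C^1$.

\subsection{The surgery}

\begin{proposition}[Local Surgery]\label{prop:surgery}
Let $\cK$ be admissible. For each large $n$ there is a map $S_n$ from $\cK$ to the harmonic maps $\Omega\to\Sph$, continuous in $C^1(\overline\Omega)$ and with image bounded in $C^{1,1/2}(\overline\Omega)$, such that, uniformly for $u\in\cK$ as $n\to\infty$,
\begin{enumerate}
\item[(i)] $\|S_nu-u\|_{C^{1,1/2}(\cN)}=O(n^{-1/2})$;
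\item[(ii)] $j(S_nu)=2-j(u)$ and $\AlgArea(S_nu)-\AlgArea(u)=4\pi(1-j(u))+o(1)$;
\item[(iii)] $E(S_nu)=8\pi n+O(1)$.
\end{enumerate}
\end{proposition}

The estimate (i) holds up to $\partial\Omega$, in the same norm in which $\cK$ is bounded. This is what Section~\ref{sec:gluing} requires.

\begin{proof}
All estimates are uniform on $\cK$. We use the norm
\[
\|f\|_n=\sup|f|+n^{-1/2}[f]_{C^{0,1/2}}\le C\bigl(\sup|f|+n^{-1}\sup|df|\bigr).
\]
Composition with a smooth function is Lipschitz on bounded sets for this norm, uniformly in $n$.

\smallskip\noindent\textbf{Step 1: the inverse transformation on the collar.}
Let $\sigma_+$ and $\sigma_-$ be the solutions of \eqref{eq:riccati} for $(u,\lambda_0)$ with $t=-t_*$ at $z_T$ and at $z_B$, respectively. By Lemma~\ref{lem:track}(a) along (P2), $\sigma_\pm$ has $t=-t_*+o(1)$ on $\cN^\pm$. Let $(v_\pm,\tau_\pm)$ be the transform of $(u,\sigma_\pm)$, and let $X_\pm$ be its jet. Lemma~\ref{lem:backlund}(3) gives, on $\cN^\pm$,
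\begin{equation}\label{eq:vpm}
v_\pm-u=O(n^{-1}),\qquad dv_\pm-du=o(1),\qquad \tau_\pm=t_*e_2e_1^*+o(1).
\end{equation}
By \eqref{eq:matrix} we have $d\sigma_\pm=O(n)$, so $\|X_\pm\|_n=O(1)$.

The two paths (P2) to a point of $\cN^+\cap\cN^-$ share their last segment, whose length is bounded below. By Lemma~\ref{lem:track}(b) with $\eps=0$, the difference $\sigma_+-\sigma_-$ is exponentially small on this overlap. So is its derivative, by \eqref{eq:matrix}. Thus, for some $c_1>0$,
\begin{equation}\label{eq:overlap}
\|X_+-X_-\|_n=O(e^{-c_1n})\quad\text{on }\cN^+\cap\cN^-.
\end{equation}

Take a smooth partition of unity $\chi_0,\chi_+,\chi_-$ on $\overline\Omega$, with $\chi_0$ supported in $\Omega\setminus\cN$ and $\chi_\pm$ supported in the interior of $\cN^\pm$ relative to $\overline\Omega$. Put
\[
U=\chi_0u+\chi_+v_++\chi_-v_-.
\]
The difference $D$ of two harmonic maps with bounded gradients satisfies $|\Delta D|\le C(|D|+|\nabla D|)$. So interior estimates and \eqref{eq:vpm} give $v_\pm-u=O(n^{-1})$ in $C^1$ on $\supp\chi_0\cap\supp\chi_\pm$. Together with \eqref{eq:overlap}, this yields $\|\cT(U)\|_{L^\infty}=O(n^{-1})$. Also $\|U-u\|_{C^1}=o(1)$.

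Lemma~\ref{lem:correction} now provides $\zeta$ with $\|\zeta\|_{C^{1,1/2}}=O(n^{-1})$ such that
\[
v=\frac{U+\zeta}{|U+\zeta|}
\]
is harmonic on all of $\Omega$. The difference $v-u$ is $o(1)$ in $C^1(\overline\Omega)$. It is $O(n^{-1})$ in $C^0(\overline\Omega)$, hence also in $C^1$ on compact subsets of $\Omega$. Moreover
\begin{equation}\label{eq:vclose}
\|(v,dv)-(v_\pm,dv_\pm)\|_n=O(n^{-1})\quad\text{on }\cN\cap\{\pm\Im z\ge0\}.
\end{equation}

\smallskip\noindent\textbf{Step 2: exact quantization.}
From now on $e_1,e_2,a,b,t_*$ and the system \eqref{eq:lax} refer to $v$, while $p$, $\omega$ and $\lambda_0$ are unchanged. We keep $v$ fixed and let $\lambda$ vary in the disk $|\lambda-\lambda_0|\le\sqrt n$.

Let $\psi^R$ and $\psi^L$ be the solutions with $(\psi_1,\psi_2)=(1,e_2^*\tau_+e_1)$ at $z_R$ and at $z_L$, respectively. They are holomorphic in $\lambda$. By Lemma~\ref{lem:track}(a) along (P1), their quotients $t^R$ and $t^L$ equal $t_*+o(1)$ on the right and left halves of $\cN$, respectively. All derivatives of $v$ are bounded on $\{\rho\le9/2\}$. So Lemma~\ref{lem:track}(c) gives
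\begin{equation}\label{eq:onC}
t=t_*+O(n^{-1}),\qquad bt=p+O(n^{-1})\qquad\text{on }\cC,
\end{equation}
where $t$ stands for $t^R$ on the right half and for $t^L$ on the left half.

On the solution space consider the linear functionals
\[
\Lambda_\pm(\psi)=(\psi_2+t_*\psi_1)(z_\pm).
\]
They are independent. Indeed, a nonzero solution with $\Lambda_+=0$ has quotient $-t_*$ at $z_+$. By Lemma~\ref{lem:track}(a) along (P3), its quotient at $z_-$ is $t_*+o(1)$, so $\Lambda_-\neq0$. Consequently $\psi^R$ and $\psi^L$ are proportional if and only if
\[
Q(\lambda):=\frac{\Lambda_+(\psi^R)}{\Lambda_-(\psi^R)}\cdot\frac{\Lambda_-(\psi^L)}{\Lambda_+(\psi^L)}=1.
\]

Integrate $d\log\psi_1$ from \eqref{eq:linear} along the two halves of $\cC$. This gives $Q=\exp(\lambda\omega+\Theta(\lambda))$, where
\[
\Theta=\oint_{\cC}\bigl(\lambda(bt-p)\,dz+\lambda^{-1}\bar at\,d\bar z\bigr)
+\Bigl[\log\frac{t^R+t_*}{t^L+t_*}\Bigr]_{z_-}^{z_+}+i\theta_v.
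\]
The logarithm is the principal one, and $e^{i\theta_v}$ accounts for the holonomy of $e_1$ around $\cC$. Up to a fixed sign, we may take $\theta_v$ to be half the algebraic area of $v$ inside $\cC$. Thus $\Theta$ is holomorphic in $\lambda$ and continuous in $u$. By \eqref{eq:onC} it is bounded independently of $n$.

By Rouch\'e's theorem the equation
\[
(\lambda-\lambda_0)\omega+\Theta(\lambda)=0
\]
has exactly one root in the disk. This root depends continuously on $u$ and satisfies $\lambda-\lambda_0=O(1)$. At this root $Q=e^{2\pi in}=1$, so $\psi^R$ and $\psi^L$ are multiples of one solution $\psi$. We define $S_nu$ to be the transform of $v$ by $\lambda$ and $\psi$.

For fixed $n$, each operation above is continuous in $C^1$ and preserves boundedness in $C^{1,1/2}$. Hence $S_n$ has the stated continuity and boundedness.

\smallskip\noindent\textbf{Step 3: proof of (i).}
Let $\tau$ be the Riccati solution defined by $\psi$, and let $X$ be the jet of $(v,\tau)$. On $\cN\cap\{\pm\Im z\ge0\}$ we compare $\tau$ with $\tau_\pm$ along (P1). By \eqref{eq:vclose}, parallel frames for $v$ and $v_\pm$ can be chosen $O(n^{-1})$ apart, and then so are their coefficients $a,b$. We also have $\lambda/\lambda_0=1+O(n^{-1})$. The initial values differ by $O(n^{-1})$, by their definition and \eqref{eq:overlap}.

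Lemma~\ref{lem:track}(b) gives $\tau-\tau_\pm=O(n^{-1})$, and then \eqref{eq:matrix} gives $d(\tau-\tau_\pm)=O(1)$. Hence $\|X-X_\pm\|_n=O(n^{-1})$, and Lemma~\ref{lem:backlund}(3) yields
\[
\|\cB_{1/\lambda}(X)-\cB_{1/\lambda_0}(X_\pm)\|_n=O(n^{-1}).
\]
The first jet belongs to $S_nu$. The second is the jet of $(u,\sigma_\pm)$, by Lemma~\ref{lem:backlund}(2). This proves (i).

\smallskip\noindent\textbf{Step 4: proof of (ii) and (iii).}
By (i), the Hopf differential of $S_nu$ has two zeros, and they lie inside $\cC$. Since $v$ is $C^1$-close to $u$, we have $j(v)=j(u)$. By Lemma~\ref{lem:backlund}(1), the coefficient $\tilde b$ of $S_nu$ has $j(v)$ zeros. Hence $j(S_nu)=2-j(u)$.

By the Gauss--Bonnet formula in $u^*T\Sph$, the number $2\pi j(u)$ is the algebraic area inside $\cC$ plus the total rotation of $\partial u$ along $\cC$ relative to parallel transport. The same holds for $S_nu$. The two rotation terms differ by $o(1)$, by (i) and interior estimates. This proves (ii).

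Finally, \eqref{eq:crum} and \eqref{eq:onC} give $\partial_z\log|\psi|^2=-\lambda a/t+O(1)=\lambda p+O(1)$ on $\cC$. Integrate the first identity in \eqref{eq:crum} over the inside of $\cC$, and use (i) outside $\cC$. We obtain
\[
\int_\Omega|\tilde b|^2=\frac{\lambda\omega}{2i}+O(1)=\pi n+O(1).
\]
Since $E(S_nu)=\AlgArea(S_nu)+8\int|\tilde b|^2$ by \eqref{eq:ab}, (iii) follows.
\end{proof}

\section{Restoring the boundary values}\label{sec:gluing}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Around each $I_i$ use the coordinate \eqref{eq:normal} and the diamond of Section~\ref{sec:surgery}. Take $\ell$ so small that the closed diamonds are disjoint and lie in $V\cap B_1$. We now write $\Omega$ and $\cN$ for the unions of the diamonds and of their collars, and let $S_n$ act on each component. Fix an open set $\Omega'$ with $\Omega\Subset\Omega'\Subset B_1$.

Let $Z$ be the space of distributions $\Delta f$, where $f\in C^{1,1/2}(\overline{B_1};\R^3)$ has zero trace, with the norm of $f$. We call the topology given by $\|f\|_{C^1}$ the \emph{weak} topology of $Z$. By Schauder theory, $Z$ contains the bounded functions and the first derivatives of $C^{0,1/2}$ functions, and multiplication by a smooth function is bounded on $Z$. The operator $\cT$ is smooth from a neighborhood of $u$ in $C^{1,1/2}$ to $Z$. Since $u$ is nondegenerate,
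\begin{equation}\label{eq:ift}
U\longmapsto\bigl(\cT(U),U|_{\partial B_1}\bigr)
\end{equation}
is a local diffeomorphism at $u$. On small closed balls its inverse is also continuous for the weak and $C^1$ topologies, by local uniqueness and the Arzel\`a--Ascoli theorem.

For a small $\delta>0$ consider the convex set
\[
\cX=\{F\in Z:\ \|F\|_Z\le\delta,\ \supp F\subset\overline{\Omega'}\setminus\Omega\},
\]
which is compact in the weak topology. For $F\in\cX$ let $U$ be the solution of $\cT(U)=F$ near $u$ with the same trace as $u$. The maps $U/|U|$ are harmonic on $\Omega$. If $\delta$ is small, they form an admissible family on the $i$th diamond, with $j=j_i$.

Fix a linear operator that extends functions on $\cN$ to functions with compact support in $\Omega'$, and that is bounded in $C^0$ and in $C^{1,1/2}$. Let $e$ be the extension of $|U|\,S_n(U/|U|)-U$, and define
\begin{equation}\label{eq:sharp}
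U^\sharp=\begin{cases}|U|\,S_n(U/|U|)&\text{on }\Omega,\\ U+e&\text{on }\cN\cup(\overline{B_1}\setminus\Omega),\end{cases}
\qquad F^\sharp=\cT(U)-\cT(U^\sharp).
\end{equation}
The two formulas agree on $\cN$, so $U^\sharp\in C^{1,1/2}(\overline{B_1})$. Both terms of $F^\sharp$ vanish in $\Omega$, and $U^\sharp=U$ outside $\Omega'$. Thus $F^\sharp$ is supported in $\overline{\Omega'}\setminus\Omega$.

Let $\chi$ be a smooth function equal to $0$ near $\overline{\Omega\setminus\cN}$ and to $1$ near $\overline{B_1}\setminus\Omega$. Then $F^\sharp=\chi\,(\cT(U)-\cT(U+e))$. Proposition~\ref{prop:surgery}(i) therefore gives
\begin{equation}\label{eq:small}
\|F^\sharp\|_Z\le C\|e\|_{C^{1,1/2}}=O(n^{-1/2}).
\end{equation}
For large $n$, the map $F\mapsto F^\sharp$ sends $\cX$ to itself and is continuous in the weak topology. By Schauder's theorem it has a fixed point, and at a fixed point $\cT(U^\sharp)=0$.

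The harmonic function $\log|U^\sharp|$ vanishes on $\partial B_1$. So $u_n=U^\sharp$ is a harmonic map into $\Sph$ with the trace of $u$. It is smooth up to the boundary by elliptic regularity. By \eqref{eq:small}, $U\to u$ in $C^{1,1/2}$, and $u_n\to u$ in $C^1$ outside $\Omega$. The energy is given by Proposition~\ref{prop:surgery}(iii). The degree is given by (ii), because $\AlgArea(u_n)-\AlgArea(u)=4\pi\deg(u_n,u)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We first approximate the trace by that of a meromorphic function. We then deform this function into a harmonic map with a nearly prescribed Hopf differential. Holomorphic maps are understood to be smooth on $\overline{B_1}$. If such a map $f$ has an immersed trace, then $m(f)-1$ is the number of its critical points, by the argument principle.

\begin{lemma}\label{lem:mero}
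Let $g$ be a smooth immersion. There are $\phi\in\operatorname{Diff}^+(\partial B_1)$ arbitrarily close to the identity such that $g\circ\phi$ is the trace of a holomorphic map $f\colon B_1\to\Sph$ whose critical points are all simple. Their number can be taken arbitrarily large.
\end{lemma}

\begin{proof}
We use the following consequence of the continuity theorem of Earle and Schatz \cite{ES}. Suppose that smooth maps $\hat f_k$ satisfy Beltrami equations whose coefficients tend to zero in $C^\infty(\overline{B_1})$. Then there are diffeomorphisms $\Phi_k\to\mathrm{id}$ of $\overline{B_1}$ such that $\hat f_k\circ\Phi_k$ is holomorphic.

Regard $g$ as complex valued, in a stereographic coordinate whose pole it avoids. Let $g_l$ be its Fourier coefficients, and put $f_k=\sum_{|l|\le k}g_lz^l$. On the collar $1-1/k\le r\le1$, each derivative of $f_k$ is bounded independently of $k$. Hence $|f_k'|$ is bounded below there for large $k$. Let $\chi$ be a cutoff function with $\chi(0)=1$ and support in $(-1,1)$, and set
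\[
\hat f_k(re^{i\theta})=f_k(re^{i\theta})+\chi\bigl(k(1-r)\bigr)\,(g-f_k)(e^{i\theta}).
\]
This map has trace $g$. The added term tends to zero in $C^\infty$, because the $g_l$ decay faster than any power. So the principle above gives a holomorphic map $f$ with trace $g\circ\phi$, where $\phi$ is close to the identity.

Near an interior point write $f=\zeta^d$, using a local coordinate $\zeta$ and a M\"obius coordinate on $\Sph$. Let $\chi$ now be a cutoff function equal to $1$ near $\zeta=0$. If $d\ge3$, replacing $f$ by $\zeta^d+\eps\chi\zeta$ splits the critical point into simple ones. If $d=1$, replacing $f$ by $\zeta+\eps\chi/\zeta$ creates two new simple critical points. In both cases the Beltrami coefficient tends to zero smoothly with $\eps$, so the principle applies again. Finitely many such modifications prove the lemma.
\end{proof}

\begin{lemma}\label{lem:hopf}
Let $f\colon B_1\to\Sph$ be holomorphic, with immersed trace $g$ and only simple critical points. Let $q_1$ be a polynomial that vanishes at these points. Then there are nondegenerate harmonic maps $u_\eps\to f$ in $C^\infty(\overline{B_1})$, with traces $g\circ\phi_\eps$ and $\phi_\eps\to\mathrm{id}$, whose Hopf scalars satisfy $\eps^{-1}q(u_\eps)\to q_1$ uniformly.
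\end{lemma}

\begin{proof}
The bundle $f^*T\Sph$ is a Hermitian holomorphic line bundle, and the Jacobi equation along $f$ is $\nabla_z\nabla_{\bar z}W=0$. A Jacobi field with zero trace is holomorphic, by integration by parts, and so it vanishes. Thus $f$ is nondegenerate.

With a suitable normalization of the Hermitian product, the first variation of $q$ in the direction $W$ is $\langle\partial f,\nabla_{\bar z}W\rangle$. By the hypothesis on $q_1$, there is a smooth section $\sigma$ with $\langle\partial f,\sigma\rangle=q_1$. Applying $\partial_{\bar z}$ shows that $\nabla_z\sigma=0$. Consider the linear Riemann--Hilbert problem
\[
\nabla_{\bar z}W=\sigma\quad\text{in }B_1,\qquad W\in\R g'\quad\text{on }\partial B_1.
\]
For a line bundle over the disk, such a problem has a smooth solution whenever its Maslov index is at least $-1$ \cite[Appendix C]{MS}. Here the index is $2m(f)\ge2$.

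The solution $W$ is a Jacobi field, and $W=\alpha g'$ on the boundary with $\alpha$ real. Put $\phi_\eps(\theta)=\theta+\eps\alpha(\theta)$. The implicit function theorem gives nondegenerate harmonic maps $u_\eps$ with trace $g\circ\phi_\eps$, depending smoothly on $\eps$. Their derivative at $\eps=0$ is a Jacobi field with the same trace as $W$, so it is $W$. Hence $q(u_\eps)=\eps q_1+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A reflection of $\Sph$ changes the sign of the rotation number, so it suffices to treat $m\ge1$. Let $\mathcal O_m$ be the set of immersions that have a harmonic extension $u$ as in Theorem~\ref{thm:chain} with
\[
m(u)+2\sum_i(1-j_i)=m.
\]
This set is open, by the implicit function theorem and the persistence of saddle connections. By Theorem~\ref{thm:chain}, each of its members has harmonic extensions of rotation number $m$ and unbounded energy. We show that $g\circ\phi\in\mathcal O_m$ for some $\phi$ arbitrarily close to the identity.

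Take $f$ from Lemma~\ref{lem:mero} with $m(f)>m$. Then $m(f)=m+2N$ with $N\geq1$, and $f$ has $m-1+2N\ge2N$ critical points. Order them as $z_1,z_2,\dots$ by a real linear function that separates them. The segments $[z_{2i-1},z_{2i}]$, $1\le i\le N$, are disjoint and contain no other critical point.

By Runge's theorem there is a polynomial multiple $q_1$ of $\prod_k(z-z_k)$ that, near the $i$th segment, is as close as we wish to $(z-z_{2i-1})(z-z_{2i})$. The segment is a saddle connection of the latter function. So, for small $\eps$, the map $u_\eps$ of Lemma~\ref{lem:hopf} has $N$ disjoint saddle connections near these segments.

Near each of $z_1,\dots,z_{2N}$ the section $\partial u_\eps$ has a zero, because $\partial f$ does, and $q(u_\eps)$ has only one zero there. Hence every $j_i$ equals $2$. Since $m(u_\eps)-2N=m$, the trace of $u_\eps$ belongs to $\mathcal O_m$.

Applying this to every reparametrization of $g$ proves the first assertion. It also shows that $\mathcal O_m$ is dense among the immersions whose rotation numbers have the parity of $m$. Immersions are open and dense in $C^\infty(\partial B_1;\Sph)$, and the parity is locally constant. Intersecting over all $m\neq0$ of each parity proves the second assertion. The only class left out has $m=0$, and an embedding has no such class.
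\end{proof}

\subsection{Proof of Theorem~\ref{thm:cmc}}

By scaling we take $H=1$. We parametrize $1$-disks conformally, with the orientation for which $-\Delta Y=2Y_x\times Y_y$. The normal $\nu=Y_x\times Y_y/|Y_x\times Y_y|$ is harmonic, and $dY$ is the complex linear part of $d\nu$:
\begin{equation}\label{eq:kenmotsu}
2Y_x=\nu_x-\nu\times\nu_y,\qquad 2Y_y=\nu_y+\nu\times\nu_x.
\end{equation}
Conversely, let $\nu$ be harmonic with $\partial\nu$ nowhere zero. Then \eqref{eq:kenmotsu} is integrable and defines a conformal immersion with mean curvature $1$ and normal $\nu$ \cite{Kenmotsu}. Its area is $\frac12(E(\nu)+\AlgArea(\nu))$.

\begin{proposition}\label{prop:plateau}
Let $Y_0$ be a nondegenerate $1$-disk whose trace $\gamma_0$ is a Jordan curve. Suppose that its normal $\nu_0$ is a nondegenerate harmonic map with a saddle connection. Then $\gamma_0$ spans $1$-disks of arbitrarily large area.
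\end{proposition}

\begin{proof}
We repeat the argument of Section~\ref{sec:gluing} for $u=\nu_0$, with the boundary curve as a second unknown.

\smallskip\noindent\textbf{Step 1: nearby disks.}
Let $\cY$ be the closed ball of small radius $\delta'$ about $\gamma_0$ in $C^{2,1/2}(\partial B_1;\R^3)$. It is convex, and compact in $C^2$. For $\gamma\in\cY$, add to $Y_0$ the harmonic extension of $\gamma-\gamma_0$ and a field $\varphi\nu_0$ with zero trace. Since $Y_0$ is nondegenerate, the implicit function theorem gives a unique small $\varphi\in C^{2,1/2}$ for which the mean curvature is $1$.

Pass to isothermal parameters normalized at three boundary points. We obtain a conformal immersion $Y_\gamma$ with trace $\gamma\circ\phi_\gamma$, where $Y_\gamma$ and $\phi_\gamma$ are $C^{2,1/2}$-close to $Y_0$ and the identity. Its normal $\nu_\gamma$ is harmonic and $C^{1,1/2}$-close to $\nu_0$. By uniqueness and compactness, $\gamma\mapsto(Y_\gamma,\phi_\gamma)$ is continuous in $C^2$.

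\smallskip\noindent\textbf{Step 2: the boundary correction.}
Let $\cX$ be as in Section~\ref{sec:gluing}. For $(F,\gamma)\in\cX\times\cY$ use \eqref{eq:ift} to solve
\[
\cT(U)=F,\qquad U|_{\partial B_1}=\nu_\gamma|_{\partial B_1}.
\]
Then $\|U-\nu_\gamma\|_{C^{1,1/2}}\le C\delta$. Near $\partial B_1$ both maps solve $\cT=0$, so $\Delta(U-\nu_\gamma)$ is $O(\delta)$ in $C^{0,1/2}$ there. Since $U-\nu_\gamma$ has zero trace, the boundary Schauder estimate shows that
\[
k=\tfrac12\,\nu_\gamma\times\partial_r(U-\nu_\gamma)
\]
is $O(\delta)$ in $C^{1,1/2}(\partial B_1)$. Let $\bar k$ be its mean, and set
\[
K(\theta)=\int_0^\theta(k-\bar k),\qquad \gamma^\sharp=\gamma_0-K\circ\phi_\gamma^{-1}.
\]
Then $\|\gamma^\sharp-\gamma_0\|_{C^{2,1/2}}\le C\delta$. We choose $\delta$ so small that $\gamma^\sharp\in\cY$.

\smallskip\noindent\textbf{Step 3: two surgeries.}
For small $\delta$ and $\delta'$, the maps $U/|U|$ form an admissible family $\cK$ on $\Omega$, and \eqref{eq:admissible} holds with $\delta_0/2$. Its members have $j=0$, since $\partial\nu_0$ has no zeros. By Proposition~\ref{prop:surgery}(i) and the maximum principle for $q$, the family $S_n(\cK)$ is admissible for large $n$. So the proposition applies to it as well.

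For $n'$ large, the composition $S=S_{n'}\circ S_n$ satisfies, for all $u\in\cK$,
\[
\|Su-u\|_{C^{1,1/2}(\cN)}\le Cn^{-1/2}+C_n\,{n'}^{-1/2},\qquad j(Su)=0.
\]
Define $U^\sharp$ and $F^\sharp$ by \eqref{eq:sharp}, with $S$ in place of $S_n$, and fix $n$ large. For all large $n'$, the map $(F,\gamma)\mapsto(F^\sharp,\gamma^\sharp)$ sends $\cX\times\cY$ to itself. It is continuous for the weak and $C^2$ topologies, so it has a fixed point.

\smallskip\noindent\textbf{Step 4: the new disk.}
At the fixed point, $\nu=U^\sharp$ is a harmonic map into $\Sph$. The section $\partial\nu$ has no zeros in $\Omega$, because $j=0$. It has none outside $\Omega$, where $\nu$ is $C^1$-close to $\nu_0$. So \eqref{eq:kenmotsu} defines a $C^{1,1/2}$ immersion $Y$ of $\overline{B_1}$ with mean curvature $1$.

We have $\nu=U$ near $\partial B_1$ and $\nu=\nu_\gamma$ on $\partial B_1$. Hence, on the boundary,
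\[
Y_\theta=\tfrac12(\nu_\theta+\nu\times\nu_r)=(Y_\gamma)_\theta+k.
\]
Both curves are closed, so $\bar k=0$. After a translation, the identity $\gamma=\gamma^\sharp$ gives
\[
Y|_{\partial B_1}=\gamma\circ\phi_\gamma+K=\gamma_0\circ\phi_\gamma.
\]
Near a boundary point the surface is a $C^{1,1/2}$ graph of constant mean curvature over a smooth domain, with smooth boundary values. It is therefore smooth up to the boundary. By Proposition~\ref{prop:surgery}(ii) and (iii), its area is $4\pi n'+O(1)$ as $n'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cmc}]
Let $\mathcal U_1$ be the set of Jordan curves that span a disk as in Proposition~\ref{prop:plateau}. It is open, by Step 1 of that proof and the persistence of saddle connections. Property (1) is the proposition.

The two nondegeneracy conditions can always be achieved by shrinking. Indeed, by unique continuation, each Dirichlet eigenvalue of either Jacobi operator on $B_r$ decreases strictly with $r$ \cite{Smale}. So $Y(r\,\cdot)$ and its normal are nondegenerate for all but countably many $r<1$. For (2) and (3) it is therefore enough to approximate a given disk by disks whose normals have a saddle connection.

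A circle of radius at most $1$ spans a cap of a unit sphere. Its normal is holomorphic and has no critical points. Apply Lemma~\ref{lem:hopf} with $q_1=z^2-\frac14$, and integrate \eqref{eq:kenmotsu} with $\nu=u_\eps$. This proves (2).

For (3), let $Y_0$ be any $1$-disk, with normal $\nu_0$. Let $\iota\colon\C\to T_{\nu_0(1)}\Sph$ be an orientation-preserving linear isometry. Let $W$ be a polynomial in $1/(\zeta-1)$, to be chosen below. On $\Re\zeta\le0$ it is bounded, and $|W'|\le C(1+|\zeta|)^{-2}$. Put
\[
U_\eps(z)=\nu_0(z)+\eps\,\iota\bigl(\overline{W(\zeta)}\bigr),\qquad \zeta=\frac{z-1}{\eps}.
\]
The added term is harmonic, is bounded in $C^1$, and tends to zero in $W^{1,4}$. Hence $\cT(U_\eps)\to0$ in $L^4$. Lemma~\ref{lem:correction} on $B_1$, followed by normalization, gives harmonic maps $\nu_\eps$ with
\[
\nu_\eps=\nu_0+o(1),\qquad d\nu_\eps=d\nu_0+\iota\bigl(\overline{W'(\zeta)\,dz}\bigr)+o(1)
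\]
uniformly on $\overline{B_1}$. Here we used that $|z-1|\,|W'(\zeta)|\to0$ uniformly.

The new term in $d\nu_\eps$ is antilinear, so $\partial\nu_\eps\to\partial\nu_0$ uniformly. The surfaces given by \eqref{eq:kenmotsu} are thus immersed and converge to $Y_0$ in $C^1$. On the other hand, locally uniformly on $\Re\zeta<0$,
\[
q(\nu_\eps)(1+\eps\zeta)\longrightarrow q(\nu_0)(1)+c_2W'(\zeta).
\]
The constant $c_2$ does not depend on $W$, and it is nonzero because $\partial\nu_0(1)\ne0$. By Runge's theorem we can choose $W$ so that this limit is close to $(\zeta+2)(\zeta+3)$ near $[-3,-2]$. Then $\nu_\eps$ has a saddle connection for small $\eps$, which proves (3).
\end{proof}

\section{Further remarks}\label{sec:further}

The rigidity theorems of \cite{GHHLW,Espinar,MN} work by forcing the Hopf differential to vanish. Theorem~\ref{thm:chain} limits how far such results can extend. Whenever the solutions of \eqref{eq:HM} for a given $g$ have bounded energy, no nondegenerate solution can have a saddle connection.

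Theorem~\ref{thm:main} is a generic statement. It applies to generic parametrizations of a multiply covered latitude circle, but it does not decide the constant-speed traces $g_{R,m}$ of \cite{GHHLW}. Their non-equivariant solutions are degenerate because of the rotational symmetry. The class of rotation number zero also remains open. It cannot be reached from a nearly conformal map by our surgery, since the number of zeros of $\partial u$ or of $\bar\partial u$ would have to become negative.

Finally, we do not know whether Theorem~\ref{thm:cmc}(3) holds in the $C^\infty$ topology. A disk without umbilics keeps this property under smooth perturbations, so a proof would have to start from a different solution.

\appendix

\section{Verification of the B\"acklund transformation}\label{app:backlund}

\begin{proof}[Proof of Lemma~\ref{lem:backlund}]
Differentiating $P^2=P$ gives $\sA_{\bar z}-[\sA,\sA^*]=P^\perp P_{z\bar z}P$. So $u$ is harmonic exactly when
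\begin{equation}\label{eq:A}
\sA_{\bar z}=[\sA,\sA^*].
\end{equation}
This implies the integrability condition of \eqref{eq:lax}. The regularity of $\psi$ follows from the equation.

The line $\C\psi$ is spanned by a solution of \eqref{eq:lax} if and only if
\begin{equation}\label{eq:Pi}
\Pi_{\bar z}=(1-\bar\mu)\,\Pi\sA^*\Pi^\perp+(\mu^{-1}-1)\,\Pi^\perp\sA^*\Pi.
\end{equation}
The constant $c$ satisfies
\[
|c|=|\mu|,\qquad (1-c)(1-\bar\mu)=(1-c)\,\bar c\,(1-\mu^{-1})=1-|c|^2.
\]
Therefore \eqref{eq:Pi} is equivalent to $G^*G_{\bar z}=[G^*G,\sA^*]$, that is, to
\begin{equation}\label{eq:G}
G_{\bar z}=G\sA^*-\hat\sA^*G,\qquad\text{where }\hat\sA=G\sA G^{-1}.
\end{equation}
From \eqref{eq:A} and \eqref{eq:G} we get $\hat\sA_{\bar z}=[\hat\sA,\hat\sA^*]$.

Let $\hat P=\tilde P^\perp$ be the projection that represents $-\tilde u$. Off the isolated zeros of $a$, the image of $\hat\sA$ is $\tilde L$. Differentiating $\hat P\hat\sA=0$ gives $(\hat P_{\bar z}-\hat\sA^*)\hat\sA=0$, and hence $\hat\sA=\hat P^\perp\hat P_z$. So $\hat\sA$ is the matrix $\sA$ of the map $-\tilde u$. By \eqref{eq:A} this map is harmonic, and so is $\tilde u$. In the Hilbert--Schmidt norm $|\tilde b|=|\hat\sA|$, which is comparable to $|a|$.

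By \eqref{eq:lax}, $\partial_z\log|\psi|^2=(\bar\mu^{-1}-\mu)\tr(\Pi\sA)$. This is the second formula in \eqref{eq:crum}. By \eqref{eq:A} and \eqref{eq:Pi},
\[
\partial_{\bar z}\tr(\Pi\sA)=\mu^{-1}|\Pi\sA\Pi^\perp|^2-\bar\mu\,|\Pi^\perp\sA\Pi|^2.
\]
Consequently
\[
\partial_{\bar z}\partial_z\log|\psi|^2=(|c|^{-2}-1)|\Pi\sA\Pi^\perp|^2+(|c|^2-1)|\Pi^\perp\sA\Pi|^2=|\hat\sA|^2-|\sA|^2.
\]
This proves (1).

Put $s=\lambda t$. Computing $Ge_2$ shows that $\tilde L$ is spanned by $e_1+we_2$, where
\begin{equation}\label{eq:w}
w=\frac{s+c/\bar s}{1-c}=\frac{\eta(1-\bar\eta^2)\,t-\bar\eta(1-\eta^2)/\bar t}{1-|\eta|^4}.
\end{equation}
We use the frame
\[
\tilde e_1=\frac{e_1+we_2}{\sqrt{1+|w|^2}},\qquad \tilde e_2=\frac{-\bar we_1+e_2}{\sqrt{1+|w|^2}}.
\]
Equation \eqref{eq:G} is unchanged when $(G,\sA,\hat\sA)$ is replaced by $(cG^{-1},\hat\sA,\sA)$, and $cG^{-1}=\Pi^\perp+c\,\Pi$. So the line $\psi^\perp$ is spanned by a solution of \eqref{eq:lax} for $-\tilde u$. This line contains $-\bar se_1+e_2$, whose components in the new frame have ratio
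\[
\frac{\bar w-\bar s}{1+w\bar s}=\frac{\bar c\,(1-c)}{s\,(1-\bar c)}=-\frac\lambda t.
\]
In the frame $(\tilde e_2,\tilde e_1)$ the map $-\tilde u$ has coefficients $(-\tilde b,-\tilde a)$, and we have found that $-1/t$ solves its Riccati equation. Taking reciprocals shows that $\tilde\tau=-t\,\tilde e_2\tilde e_1^*$ solves \eqref{eq:riccati} for $\tilde u$. Since $w$ is odd in $t$, a second transformation restores $e_1$, $e_2$ and $t$. This proves (2).

For (3), the pair $(\tilde P,\tilde\tau)$ is smooth in $(\eta,P,\tau)$ by \eqref{eq:w}, and $d\tilde P$ is determined by
\[
\tilde\beta=\frac{\beta+w^2\bar\beta+dw}{1+|w|^2}.
\]
In $dw$, the forms $dt$ and $d\bar t$ occur only through $\eta\,dt$ and its conjugate. By \eqref{eq:riccati} these are smooth in $\eta$, also at $\eta=0$. At $\eta=0$ we have $w=0$ and
\[
dw=-(a+bt^2)\,dz-(\bar b+\bar a/\bar t^2)\,d\bar z,
\]
so that $\tilde a=-bt^2$ and $\tilde b=-a/t^2$.
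\end{proof}

\section{Correction of approximate solutions}\label{app:correction}

\begin{proof}[Proof of Lemma~\ref{lem:correction}]
Write $\cT(U)=\Delta U+\sum_i\Gamma(U)(\partial_iU,\partial_iU)$, with $\Gamma(U)$ symmetric and bilinear. The linearization at $u\in\cK$ is
\[
\mathcal L_u=\Delta+\sum_iM_i\partial_i+M_0\colon W^{2,4}(\Omega)\to L^4(\Omega),\qquad M_i=2\Gamma(u)(\partial_iu,\cdot).
\]
Its coefficients are bounded. So is $\sum_i\partial_iM_i$, because $\Delta u$ is bounded. The composition of $\mathcal L_u$ with the Newtonian potential is a compact perturbation of the identity. Hence $\mathcal L_u$ has closed range, and it has a bounded right inverse if it is onto.

Suppose that $f\in L^{4/3}(\Omega)$ annihilates the range, and extend $f$ by zero. Then
\[
\Delta f=\sum_i\partial_i(M_i^Tf)-M_0^Tf\quad\text{on }\R^2.
\]
Thus $f\in W^{1,4/3}\subset L^4$, and then $f\in W^{1,4}(\R^2)$. In particular $f\in W_0^{1,4}(\Omega)$, so the product rule applies without a boundary term. It gives $f\in W^{2,4}(\R^2)$ and $|\Delta f|\le C(|f|+|\nabla f|)$. Since $f$ has compact support, unique continuation \cite{Aronszajn} gives $f=0$.

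So $\mathcal L_u$ has a right inverse $R_u$. Right inverses can be chosen continuously near each $u$, and they form a convex set. A partition of unity on $\cK$ therefore makes $u\mapsto R_u$ continuous and bounded. With $\zeta=R_uf$, the equation $\cT(U+\zeta)=0$ becomes
\[
f=-\cT(U)-\bigl(D\cT(U)-\mathcal L_u\bigr)R_uf-\mathcal Q(R_uf),
\]
where $\mathcal Q\colon W^{2,4}\to L^4$ is smooth and vanishes to second order at $0$, uniformly in $U$. Since $W^{2,4}\subset C^1$, the operator norm of $D\cT(U)-\mathcal L_u$ is at most $C\|U-u\|_{W^{1,4}}$. The contraction principle gives the solution, its bound and its continuous dependence.
\end{proof}

\end{document}
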